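\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{times}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\len}{\mathrm{length}}

\begin{document}

\title{Cotangent lines and complete families of tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The first positive power of the cotangent line on $\Mbar_{g,1}$ with a nonzero section is shown to have exponent $g^{2+o(1)}$. The main step is an obstruction to extending functions and closed 1-forms away from a separating boundary divisor. The obstruction is carried by complete curves in the boundary and persists on every finite cover of the moduli space. As a consequence, the Putman-Wieland conjecture holds for all $g\geq 4$, and finite index subgroups of the mapping class group have finite abelianization for all $g\geq 5$, as conjectured by Ivanov.
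\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{Cotangent lines}
Let $\Mbar_{g,n}$ be the stack of stable $n$-pointed complex curves of genus $g$, and let $\M_{g,n}$ be the open locus of nonsingular curves. The cotangent line
$$\bL\rightarrow \Mbar_{g,1}$$
has fiber $T_x^*X$ over $[X,x]$. A section of $\bL^k$ is a rule which selects a $k$-differential on every stable curve of genus $g$.

The bundle $\bL$ is nef and big, so high powers have many sections. Keel \cite{K} proved that $\bL$ is semiample in positive characteristic but, for $g\geq 3$, not in characteristic $0$. Neither statement tells us where the sections begin. Define the {\em threshold}
$$k(g)=\min\big\{\, k>0 \ \big|\ H^0(\Mbar_{g,1},\bL^k)\neq 0\,\big\}.$$
In genus 1 the sections are modular forms, and $k(1)=4$. Our first result determines the exponent of growth.

\begin{thm}\label{threshold}
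For all $g\geq 1$,
$$\left(\frac{g}{72\log_2 (4g)}\right)^2\ \leq\ k(g)\ \leq\ 2g(g+1).$$
\end{thm}

The upper bound comes from classical constructions. We know of no earlier lower bound which tends to infinity with $g$.

\subsection{Boundary vanishing}
Since $\bL$ is big, the lower bound cannot follow from numerical properties of divisors alone. For $g\geq 5$, let
$$\Delta_4\subset \Mbar_{g,1}$$
be the divisor whose general curve has one node and an unmarked component of genus 4. The non-numerical input is a divisorial form of Keel's theorem.

\begin{thm}\label{fixed}
For $g\geq 5$ and $k>0$, every section of $\bL^k$ on $\Mbar_{g,1}$ vanishes along $\Delta_4$.
\end{thm}

Theorem \ref{fixed} is proven in Section \ref{tails}. Fix one component of a curve with a separating node, and let the other component, the {\em tail}, move in a complete family. Smoothing the node requires a local coordinate on the tail. A change of that coordinate has the same effect as a deformation of the fixed component. If the coordinates cannot be chosen consistently over the family, every function defined near the family must be stationary under that deformation.

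The transfer of coordinate changes across a node is familiar from the sewing construction of conformal field theory \cite{TUY}. The first order obstruction is the class used by Keel on the doubled diagonal of the square of a curve. We also need a second order obstruction.

In Section \ref{ribbon}, the vanishing order along $\Delta_4$ is bounded from above by applying the Schwarz lemma where a norm of the section is maximal. Such arguments are known for Siegel modular forms, see \cite{PY}. The closest result for curves is the determination by Bakker and Grushevsky \cite{BG} of the order $(\log g)^{-2}$ of the slope of $\Mbar_g$.

\subsection{Finite covers}
The first order obstruction survives passage to any finite cover of the moduli space, whatever the ramification along the boundary. We obtain consequences for the pure mapping class group $\Mod_{g,n}$.

Let $\Sigma_{g,n}$ be a surface of genus $g$ with $n$ punctures, and let
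$$K\subset \pi_1(\Sigma_{g,n})$$
be a characteristic subgroup of finite index. Let $S_K$ be the closed surface obtained from the associated cover by filling the punctures. With the base point as an additional marking, $\Mod_{g,n+1}$ acts on $H_1(S_K,\Q)$. Putman and Wieland \cite{PW} conjectured that no nonzero vector has a finite orbit when $g\geq 2$.

\begin{thm}\label{orbits}
Let $g\geq 4$ and $n\geq 0$. For every $K$, every nonzero vector of $H_1(S_K,\Q)$ has an infinite orbit under $\Mod_{g,n+1}$.
\end{thm}

The conjecture is false in genus 2 by an example of Markovi\'c \cite{Mar}. It holds for unramified abelian covers by work of Looijenga \cite{Lo}. Landesman and Litt \cite{LL} proved it for the isotypic components attached to representations of the deck group of dimension less than $g$. Theorem \ref{orbits} places no condition on the cover. Like \cite{LL}, the proof starts from the Hodge theory of the invariant classes.

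Ivanov \cite{I} asked whether finite index subgroups of the mapping class group have finite abelianization for $g\geq 3$. The answer is known to be positive for subgroups containing the Torelli group \cite{Ha} and, in large genus, for subgroups containing a term of the Johnson filtration \cite{EH}. Theorem \ref{orbits} and the main result of \cite{PW} yield the following.

\begin{thm}\label{ivanov}
For $g\geq 5$ and $n\geq 0$, every finite index subgroup of $\Mod_{g,n}$ has finite abelianization.
\end{thm}

Theorems \ref{orbits} and \ref{ivanov} are proven in Section \ref{covers}, which is independent of Section \ref{ribbon}. They arose as by-products of the proof of Theorem \ref{fixed}. We have compared them with the work quoted above, but not systematically with the most recent literature.

\subsection{Remaining questions}
The two bounds of Theorem \ref{threshold} differ by a factor of order $(\log g)^2$, which we have not been able to remove. The Putman-Wieland conjecture in genus 3 and Ivanov's conjecture in genus 3 and 4 are not settled here. The proof of Theorem \ref{orbits} requires genus at least 2 on both sides of a separating node.

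\section{Tails}\label{tails}

\subsection{Definitions}
Let $\N$ denote either $\Mbar_{g,n}$ or the stack of triples $(X,x,v)$, where $[X,x]\in\Mbar_{g,1}$ and $v\in T_xX$ is nonzero. We work in the analytic category.

Fix a nonsingular curve $C$ carrying some of the markings (and $v$, if present), a further point $y\in C$, and a coordinate $z$ centered at $y$. A {\em family of tails} consists of
\begin{enumerate}
\item[(i)] a complete, connected, nonsingular curve $T$,
\item[(ii)] a family of nonsingular curves $D_t$ parameterized by $t\in T$,
\item[(iii)] disjoint sections giving a point $p(t)\in D_t$ and the remaining markings.
\end{enumerate}
We assume that identifying $y$ with $p(t)$ yields a stable curve of genus $g$, and hence a map
$$\iota: T\rightarrow \N.$$
Let $\bL_p$ be the cotangent line along $p$, a line bundle on $T$.

Let $j\in\{1,2\}$. An {\em atlas of order $j$} is an open cover $\{U_\alpha\}$ of $T$ with coordinates $w_\alpha$ on $D_t$ centered at $p(t)$, holomorphic in $t\in U_\alpha$, which satisfy
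\begin{equation}\label{atlas}
w_\beta=c_{\alpha\beta}(t)\Big(w_\alpha+a_{\alpha\beta}(t)\,w_\alpha^{j+1}+O(w_\alpha^{j+2})\Big).
\end{equation}
Composing two such substitutions shows $a_{\alpha\beta}\,(dw_\alpha)^j$ is a \v{C}ech cocycle. The family is {\em $j$-obstructed} if there is an atlas of order $j$ for which
$$\big[a_{\alpha\beta}\,(dw_\alpha)^j\big]\neq 0\ \in H^1(T,\bL_p^j).$$
Pull-back along a finite map of nonsingular curves is injective on coherent cohomology, by the trace. The property is therefore preserved by finite base change.

The vector field $z^{1-j}\partial_z$, on a small punctured disk about $y$ free of markings, defines a first order deformation of $C$ together with $y$, the markings, and $v$. Leaving the tail unchanged, we obtain a section
$$S_j\in H^0(T,\iota^*T_\N)$$
tangent to the boundary. The vector $S_1$ moves $y$ along $C$ and fixes everything else. The vector $S_2$ is a Schiffer variation at $y$.

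A {\em closed form along $T$} is a section of the topological inverse image under $\iota$ of the sheaf of closed holomorphic 1-forms. In other words, each $t\in T$ is assigned a germ of a closed holomorphic 1-form on the deformation space of $\iota(t)$, and the germs at nearby points come from a common representative.

\subsection{Plumbing}

\begin{prop}\label{key}
If the family of tails is $j$-obstructed, then every closed form $\Omega$ along $T$ satisfies $\Omega(S_j)=0$.
\end{prop}

\begin{proof}
The pairing $\Omega(S_j)$ is a holomorphic function on $T$ and hence constant.

For $t\in U_\alpha$ and small $q$ and $\epsilon$, define a curve $X_\alpha(t,q,\epsilon)$ as follows. Remove small disks about $y\in C$ and $p(t)\in D_t$, and insert the neck
$$\{(\zeta,\xi)\ |\ \zeta\xi=q\}$$
by the identifications
\begin{equation}\label{glue}
\zeta=z+\epsilon z^{1-j},\qquad \xi=w_\alpha
\end{equation}
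on annuli in $C$ and $D_t$ respectively. At $q=\epsilon=0$ we recover $\iota(t)$, and the derivative in $\epsilon$ is $S_j$ (which fixes our sign convention).

On $U_\alpha\cap U_\beta$, write \eqref{atlas} as
$$w_\beta=c\,w_\alpha\, h(w_\alpha),\qquad h(\xi)=1+a\,\xi^j+O(\xi^{j+1}).$$
The substitution
$$\zeta'=\zeta/h(\xi),\qquad \xi'=c\,\xi\,h(\xi)$$
identifies the neck $\zeta\xi=q$ with the neck $\zeta'\xi'=cq$. Consider the identifications which define $X_\beta(t,cq,0)$. The condition $\xi'=w_\beta$ becomes $\xi=w_\alpha$. The condition $\zeta'=z$ becomes
$$\zeta=z\,h(q/\zeta)\equiv z+a\,q^jz^{1-j} \mod q^{j+1}.$$
Hence, there is an isomorphism of families, equal to the identity at $q=0$,
\begin{equation}\label{compare}
X_\beta(t,cq,0)\cong X_\alpha(t,q,aq^j) \mod q^{j+1}.
\end{equation}

Let $\phi$ be a local primitive of $\Omega$, and let $\phi_\alpha(t)$ be the coefficient of $q^j$ in $\phi(X_\alpha(t,q,0))$. The coefficient does not depend on the constant of integration, so $\phi_\alpha$ is a holomorphic function on $U_\alpha$. By \eqref{compare},
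$$c^j\phi_\beta-\phi_\alpha=a\,\Omega(S_j).$$
Since $dw_\beta=c\,dw_\alpha$ along $p$, we find
$$\phi_\beta\,(dw_\beta)^j-\phi_\alpha\,(dw_\alpha)^j=\Omega(S_j)\cdot a_{\alpha\beta}\,(dw_\alpha)^j.$$
If the constant $\Omega(S_j)$ were nonzero, the cocycle would be a coboundary.
\end{proof}

\subsection{Two constructions}
Let $D$ be a nonsingular curve of genus at least 2 with coordinate charts $u_\alpha$. With primes denoting derivatives in $u_\alpha$, the cocycle
\begin{equation}\label{chern}
d\log u_\beta'=\frac{u_\beta''}{u_\beta'}\,du_\alpha
\end{equation}
represents a nonzero multiple of $c_1(K_D)\in H^1(D,K_D)$. Since $\deg K_D\neq 0$, the class is nonzero.

\begin{lemma}\label{first}
A family of tails with $D_t=D$ fixed of genus at least $2$ and $p:T\rightarrow D$ nonconstant is $1$-obstructed.
\end{lemma}

\begin{proof}
Take $w_\alpha=u_\alpha-u_\alpha(p(t))$. Then $\bL_p=p^*K_D$ and $a_{\alpha\beta}=u''_\beta/2u'_\beta$. The cocycle is half the pull-back of \eqref{chern}.
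\end{proof}

If the tail carries further markings, they must move without meeting $p$ or each other. We use the construction of Gonz\'alez-D\'iez and Harvey \cite{GH}.

\begin{lemma}\label{move}
Let $f:D\rightarrow E$ be a nonconstant map to an elliptic curve, and let $p_0,\ldots,p_r\in D$ have distinct images. Then $(p_0,\ldots,p_r)$ lies on a complete irreducible curve in $D^{r+1}$ which avoids all the diagonals and dominates every factor.
\end{lemma}

\begin{proof}
Translate the small diagonal of $E^{r+1}$ to pass through the point $(f(p_0),\ldots,f(p_r))$. Take a component through $(p_0,\ldots,p_r)$ of the preimage under the finite flat map $D^{r+1}\rightarrow E^{r+1}$.
\end{proof}

\begin{lemma}\label{second}
There exists a $2$-obstructed family of tails of genus $4$ with no markings other than $p$.
\end{lemma}

\begin{proof}
We use a Kodaira family \cite{Ko}. Let $D$ be a genus 2 cover of an elliptic curve. By Lemma \ref{move}, there are nonconstant maps $p_0,p_1:T\rightarrow D$ with disjoint graphs. After a finite base change, the sum of the two graphs is divisible by 2 in $\mathrm{Pic}(D\times T)$. We obtain a family of double covers
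$$D_t\rightarrow D$$
branched at $p_0(t)$ and $p_1(t)$. The curves $D_t$ have genus 4. Let $p(t)$ be the point over $p_0(t)$.

Locally on $T$, choose $w_\alpha$ with $w_\alpha^2=u_\alpha-u_\alpha(p_0(t))$. Then
$$w_\beta=c_{\alpha\beta}\Big(w_\alpha+\frac{u_\beta''}{4u_\beta'}\,w_\alpha^3+O(w_\alpha^5)\Big),\qquad c_{\alpha\beta}^2=u'_\beta,$$
so the atlas has order 2. The assignment $(dw_\alpha)^2\mapsto du_\alpha$ defines an isomorphism $\bL_p^2\cong p_0^*K_D$. It carries the cocycle to a quarter of the pull-back of \eqref{chern}.
\end{proof}

\subsection{Proof of Theorem \ref{fixed}}
A section of $\bL^k$ is a holomorphic function $F$ on the stack of triples $(X,x,v)$ which is homogeneous of degree $k$ in $v$. Let $F_0$ be the restriction to curves $C\cup D$ with $x\in C$ and $D$ of genus 4. Since $\Mbar_{4,1}$ is complete and connected, $F_0$ depends only on $(C,x,v,y)$.

Apply Proposition \ref{key} to $\Omega=dF$. Lemmas \ref{first} and \ref{second} give
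$$S_1F_0=0,\qquad S_2F_0=0$$
for all $(C,x,v,y)$ with $C$ nonsingular. By the first equation, $F_0$ is a function of $(C,x,v)$ alone. Its differential is then an element
$$Q\in H^1(C,T_C(-2x))^*=H^0(C,K_C^2(2x)).$$
The pairing of $Q$ with $z^{-1}\partial_z$ is a residue, equal to the value of $Q/dz^2$ at $y$. By the second equation, $Q$ vanishes at every $y\neq x$. Hence, $F_0$ is locally constant. Since $F_0$ is homogeneous of degree $k>0$ in $v$, we conclude $F_0=0$. \qed

\section{Ribbon graphs}\label{ribbon}

\subsection{Short subgraphs}
Let $X$ be a closed surface of genus $g$, and let $\Gamma\subset X$ be a metric graph whose complement is a disk of perimeter 1. Then $\Gamma$ has total length $\frac12$, and $H_1(\Gamma)=H_1(X)$. We allow edges to be subdivided. The {\em genus} and the {\em boundary components} of a connected subgraph are those of a regular neighborhood in $X$.

The next two Lemmas are elementary. The repeated removal of short cycles follows Balacheff, Parlier, and Sabourau \cite{BPS}.

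\begin{lemma}\label{girth}
A metric graph of length $\Lambda$ with first Betti number $b\geq 1$ contains a cycle of length at most $\frac{2\Lambda}{b}\log_2(2b)$.
\end{lemma}

\begin{proof}
Among subgraphs $G$ with $b_1(G)\geq 1$, minimize the ratio
$$\rho=\len(G)/b_1(G)\leq \Lambda/b.$$
We may take $G$ connected and without leaves. If $b_1(G)=1$, then $G$ is a cycle of length $\rho$.

Otherwise, suppress the vertices of valence 2. Every edge then has length at most $\rho$, since deleting a longer edge would lower the ratio. There are fewer than $2b$ vertices, all of valence at least 3. Counting the vertices in a ball shows there is a cycle with at most $2\log_2(2b)$ edges.
\end{proof}

\begin{lemma}\label{short}
If $g\geq 8$, there is a connected subgraph $H\subset \Gamma$ of genus $4$ with one boundary component and
$$\len(H)\leq \frac{36\log_2(4g)}{g}.$$
\end{lemma}

\begin{proof}
Choose a cycle by Lemma \ref{girth}, delete one of its edges, and repeat while the first Betti number is at least $g/2$. We obtain more than $3g/2$ cycles, independent in homology, each of length at most $2\log_2(4g)/g$. The intersection form on their span has a radical of dimension less than $g/2$. Their intersection matrix therefore has rank greater than $g$.

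Cut the boundary of the disk into $\lfloor g/8\rfloor$ equal arcs. The images of the arcs cover $\Gamma$. Assign each cycle to an arc whose image meets it. For some arc, the corresponding rows of the intersection matrix have rank at least 8. So there are cycles $c_1,\ldots,c_8$ meeting the image of that arc and cycles $d_1,\ldots,d_8$ in our collection with
$$\det(c_i\cdot d_j)\neq 0.$$
Every $d_j$ meets some $c_i$. The union of these cycles with the image of the arc is connected, has genus at least 4, and has length at most
$$\frac{16}{g}+\frac{32\log_2(4g)}{g}\leq \frac{36\log_2(4g)}{g}.$$

We finish by deleting edges. If there are several boundary components, delete an edge which borders two different ones. Connectedness and genus are preserved, and the two components merge. If there is one boundary component and the genus exceeds 4, delete an edge which is not a bridge. The genus drops by 1. The process ends with the required $H$.
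\end{proof}

\subsection{The norm}
Let $\mathbb{D}$ be the unit disk. For $F\in H^0(\Mbar_{g,1},\bL^k)$ and $[X,x]\in\M_{g,1}$, define
$$\|F\|(X,x)=\sup_h\, \big|F(X,x,h'(0))\big|,$$
where $h:\mathbb{D}\rightarrow X$ runs over injective holomorphic maps with $h(0)=x$.

The extremal map is described by a theorem of Strebel \cite[\S 23]{S}. The curve $X\setminus\{x\}$ is obtained from the half cylinder
$$P=\{\zeta\in\mathbb{C}\ |\ \mathrm{Im}\,\zeta\geq 0\}/\Z$$
by identifying finitely many boundary intervals isometrically in pairs. The disk with coordinate $e^{2\pi i\zeta}$ attains the supremum. The image of $\partial P$ is a graph $\Gamma\subset X$ as above.

\begin{lemma}\label{max}
If $g\geq 2$ and $F\neq 0$ vanishes on the whole boundary of $\Mbar_{g,1}$, then $\|F\|$ attains a maximum on $\M_{g,1}$.
\end{lemma}

\begin{proof}
By the theorems of Montel and Hurwitz, $\|F\|$ is upper semicontinuous. We need only show $\|F\|$ tends to 0 at the boundary.

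View $\Mbar_{g,1}$ as the universal curve over $\Mbar_g$, with $\bL$ as the relative dualizing sheaf. Since $\bL^3$ is relatively very ample, there is a local family of cubic differentials $\eta$ which generates $\bL^3$ at a given boundary point. For injective $h$, subharmonicity gives
$$\pi\,|\eta(h'(0))|^{2/3}\leq \int_{\mathbb{D}}|h^*\eta|^{2/3}\leq \int_X|\eta|^{2/3}=O\Big(\sum_i\log\frac{1}{|q_i|}\Big),$$
where the $q_i$ are the smoothing parameters of the nodes. On the other hand, $|F|/|\eta|^{k/3}=O(\prod_i|q_i|)$ near the boundary point.
\end{proof}

\subsection{Vanishing orders}

\begin{prop}\label{order}
Let $g\geq 8$. If a nonzero section $F$ of $\bL^k$ vanishes to order $b$ along $\Delta_4$, then
$$b\leq k\left(\frac{72\log_2(4g)}{g}\right)^2.$$
\end{prop}

\begin{proof}
Since $\bL$ is big, some power has a nonzero section $G$ vanishing on the whole boundary. The inequality for the sections $F^NG$, as $N\rightarrow\infty$, implies the inequality for $F$. We may therefore assume $F$ vanishes on the whole boundary.

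By Lemma \ref{max}, $\|F\|$ is maximal at some $[X,x]\in\M_{g,1}$. Let $v$ be the derivative at $0$ of Strebel's disk, so the maximum equals $|F(X,x,v)|$. Let $H\subset\Gamma$ be given by Lemma \ref{short}. The preimage $I\subset\partial P$ of $H$ is a finite union of closed intervals and points of total length
$$\ell=2\,\len(H).$$
We will prove $b\leq k\ell^2$.

\vspace{6pt}
\noindent{\em The annulus.} Give $X\setminus\{x\}$ the flat metric with cone points induced by $|d\zeta|$. For small $\delta>0$, the set
$$A=\{\,0<\mathrm{dist}(\,\cdot\,,H)<\delta\,\}$$
is an annulus which separates $x$ from a subsurface of genus 4. The area of $A$ is $\ell\delta+O(\delta^2)$, and every arc crossing $A$ has length at least $\delta$. By the definition of extremal length, there is a conformal coordinate
$$z:A\stackrel{\sim}{\longrightarrow}\{\,q_0<|z|<1\,\},\qquad q_0=e^{-2\pi\mu},\qquad \mu\geq \frac{\delta}{\ell+O(\delta)},$$
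with the end $|z|=1$ on the side of $x$. Let $w=q_0/z$.

Fill in the disks $|z|<1$ and $|w|<1$ on the two sides and plumb by $zw=q$. We obtain a holomorphic family of pointed stable curves $X_q$ over $|q|<1$ with
$$X_{q_0}=X,\qquad [X_0,x]\in\Delta_4.$$
Every $X_q$ contains $X\setminus(A\cup H)$.

\vspace{6pt}
\noindent{\em A disk avoiding the annulus.} Fix $\epsilon>0$. Choose a positive trigonometric polynomial $\chi$ on $\R/\Z$ satisfying
$$\chi>1 \ \text{ on } I,\qquad \chi_0=\int_0^1\chi<\ell+\epsilon.$$
Let $f$ be the polynomial in $e^{2\pi i\zeta}$ with constant term $i\chi_0$ and imaginary part $\chi$ on $\partial P$. Then $\mathrm{Im}\,f>0$ on $P$. For small $\delta$, the map
$$\zeta\mapsto\zeta+\delta f(\zeta)$$
embeds $P$ in its interior.

The image does not come within distance $\delta$ of $I$. Indeed, a point sent there lies within $O(\delta)$ of $I$, where $\mathrm{Im}\,f>1$, so its image has imaginary part greater than $\delta$. We have constructed an embedded disk in $X\setminus(A\cup H)$ centered at $x$ with derivative $e^{-2\pi\delta\chi_0}v$.

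\vspace{6pt}
\noindent{\em The Schwarz lemma.} The disk lies in every $X_q$. By maximality,
$$|F(X_q,x,v)|\leq e^{2\pi k\delta\chi_0}\,|F(X,x,v)|,\qquad 0<|q|<1.$$
The holomorphic function $q\mapsto F(X_q,x,v)$ vanishes to order at least $b$ at $0$. The Schwarz lemma at $q=q_0$ gives
$$1\leq q_0^{\,b}\,e^{2\pi k\delta\chi_0}.$$
Hence,
$$b\leq \frac{k\delta\chi_0}{\mu}\leq k(\ell+\epsilon)(\ell+O(\delta)).$$
Now let $\delta\rightarrow 0$ and then $\epsilon\rightarrow 0$.
\end{proof}

\subsection{Proof of Theorem \ref{threshold}}
For $g<8$, the lower bound is less than 1. For $g\geq 8$, a nonzero section of $\bL^k$ with $k>0$ vanishes to order $b\geq 1$ along $\Delta_4$ by Theorem \ref{fixed}. The lower bound follows from Proposition \ref{order}.

Let $\lambda$ be the determinant of the Hodge bundle. The Wronskian of a basis of differentials at $x$ defines a nonzero section
$$W\in H^0\big(\Mbar_{g,1},\,\bL^{g(g+1)/2}\otimes\lambda^{-1}\big).$$
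The theta series of the lattice $E_8$ is a Siegel modular form of weight 4 and defines a section $\theta$ of $\lambda^4$. The constant Fourier coefficient is 1, so $\theta$ does not vanish at curves with only rational components. The product $\theta\, W^4$ is a nonzero section of $\bL^{2g(g+1)}$. \qed

\section{Finite covers}\label{covers}

\subsection{Branches}
Let $Y$ be a nonsingular quasi-projective variety with a finite \'etale map
$$Y\rightarrow\M_{g,n}.$$
Let $Z$ be a nonsingular projective compactification of $Y$, and let $\Omega$ be a holomorphic 1-form on $Z$. The form $\Omega$ is closed.

Let $V$ be a polydisk chart of $\Mbar_{g,n}$ in which the boundary is $q_1\cdots q_r=0$, and let
$$V_m\rightarrow V,\qquad q_i=s_i^m,$$
be the Kummer cover. For $m$ sufficiently divisible, $Y$ pulls back to a trivial covering of the complement of the boundary in $V_m$. Each section of the covering extends to a map from $V_m$ to the normalization of $\Mbar_{g,n}$ in $Y$, and hence to a meromorphic map $V_m\dashrightarrow Z$. The indeterminacy locus has codimension at least 2, so $\Omega$ pulls back to a closed holomorphic form on $V_m$. We call the forms so obtained the {\em branches} of $\Omega$.

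At a curve with a single node, $V_m\rightarrow V$ identifies the divisor $s=0$ with the divisor $q=0$. A branch can therefore be evaluated on $S_1$.

\begin{lemma}\label{branch}
For a $1$-obstructed family of tails, every branch of $\Omega$ at every point $\iota(t)$ vanishes on $S_1$.
\end{lemma}

\begin{proof}
The group $\boldsymbol{\mu}_m$ of $m^{th}$ roots of unity acts on the coordinate $s$ and permutes the sections. The orbits correspond to the local components of the covering $Y$ near the boundary. As $t$ varies, they form a finite unramified covering of $T$. Let $T'$ be a connected component.

Given a point of $T'$, choose a section in the corresponding orbit and average the associated branch over $\boldsymbol{\mu}_m$. The result is invariant, so descends to a germ of a closed holomorphic form on $V$. It is the trace of $\Omega$ from the local component of $Y$, divided by the degree, and does not depend on any choices. We obtain a closed form $\Omega'$ along $T'$.

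The family of tails over $T'$ is $1$-obstructed, so $\Omega'(S_1)=0$ by Proposition \ref{key}. Since $\boldsymbol{\mu}_m$ acts trivially on the divisor $s=0$, averaging does not change the pull-back of a branch to that divisor.
\end{proof}

\subsection{Proof of Theorem \ref{orbits}}
Suppose a nonzero vector has a finite orbit. By Poincar\'e duality, there is a nonzero class in $H^1(S_K,\Q)$ fixed by a finite index subgroup
$$\Pi\subset\Mod_{g,n+1}.$$
We may assume $\Pi$ lies in the level 3 subgroup. The associated cover $B\rightarrow\M_{g,n+1}$ is then a nonsingular quasi-projective variety.

\vspace{6pt}
\noindent{\em The 1-form.} Remove the first $n$ sections from the universal curve over $B$. The last section identifies the fundamental group of the complement with $\pi_1(\Sigma_{g,n})\rtimes\Pi$. The cover associated to $K\rtimes\Pi$ extends over the removed sections to a smooth projective family
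$$\mathcal{S}\rightarrow B$$
with fiber $S_K$ and with the given monodromy action. Let $Z$ be a nonsingular projective compactification of $\mathcal{S}$. By Deligne's theorem on invariant cycles \cite[Theorem 4.1.1]{D}, the restriction
$$H^1(Z,\Q)\rightarrow H^1(S_K,\Q)^{\Pi}$$
is surjective. By the Hodge decomposition, some holomorphic 1-form $\Omega$ on $Z$ is nonzero on the fibers. Since $\Omega$ is closed,
\begin{equation}\label{energy}
i\int_{\mathcal{S}_b}\Omega\wedge\overline{\Omega}
\end{equation}
is a positive constant independent of $b\in B$.

Let $Y\subset\mathcal{S}$ be the complement of the points over the $n+1$ markings. Then $Y$ is finite and \'etale over $\M_{g,n+2}$. We denote the last marking, the moving point of the universal curve, by $x$.

\vspace{6pt}
\noindent{\em The degeneration.} Since $g\geq 4$, we can choose double covers $C$ and $D$ of elliptic curves with genera at least 2 summing to $g$. Choose $y$ and $n+1$ markings on $C$ with distinct images in the elliptic curve, and choose $p\in D$. Identifying $y$ with $p$ gives
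$$[X=C\cup D]\in\Mbar_{g,n+1}.$$
We will show every branch of $\Omega$ restricts to $0$ as $x$ moves along $X$.

Choose coordinates $z$ at $y$ and $w$ at $p$. Let $X(q,\epsilon)$ be the family \eqref{glue} for $j=1$,
$$\zeta\xi=q,\qquad \zeta=z+\epsilon,\qquad \xi=w.$$
Place $x$ at the point $(\zeta,\xi)=(\sigma^m,\tau^m)$ of the neck. The functions $\zeta$ and $\xi$ are local equations for the two boundary divisors of $\Mbar_{g,n+2}$ through the point where $x$ is the node. So every branch of $\Omega$ at that point pulls back to $d\phi$ for a holomorphic function $\phi(\epsilon,\sigma,\tau)$ near the origin.

Suppose $\sigma=0$ and $\tau\neq 0$. Then $x$ lies on $D$, and $\epsilon$ moves the node along $C$. For small $\tau$, the points $p$ and $x$ have distinct images in the elliptic curve. By Lemmas \ref{first} and \ref{move}, the tail $(D,p,x)$ belongs to a $1$-obstructed family. By Lemma \ref{branch}, $\phi(\epsilon,0,\tau)$ is independent of $\epsilon$. Letting $\tau\rightarrow 0$, we find
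\begin{equation}\label{one}
\phi(\epsilon,0,0)=\phi(0,0,0).
\end{equation}

Suppose $\tau=0$ and $\sigma\neq 0$. Then the node and $x$ lie on $C$ at $z=-\epsilon$ and $z=\sigma^m-\epsilon$ respectively. The tail $(D,p)$ belongs to a $1$-obstructed family by Lemma \ref{first}. By Lemma \ref{branch}, $\phi$ does not change when the node moves with $x$ fixed. In other words, $\phi(\epsilon,\sigma,0)$ is constant along the level curves of $\sigma^m-\epsilon$. Following a level curve to $\sigma=0$, we find
\begin{equation}\label{two}
\phi(\epsilon,\sigma,0)=\phi(\epsilon-\sigma^m,0,0).
\end{equation}

By \eqref{one} and \eqref{two}, $\phi(0,\sigma,0)$ is constant. Every branch therefore restricts to $0$ on $C$ near $y$. The restrictions of the branches define a holomorphic 1-form on a finite covering of $C$ with the special points removed. Each component of the covering has an end over $y$, so the form vanishes identically.

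The same argument applies with $C$ and $D$ exchanged. The special points of $C$ have distinct images in the elliptic curve, and still do after adjoining a point $x\neq y$ close to $y$. Lemmas \ref{first} and \ref{move} again supply the required families of tails. Hence, every branch restricts to $0$ on $D$ as well.

\vspace{6pt}
\noindent{\em The contradiction.} For $b$ lying over $X(q,0)$, the integral \eqref{energy} is at most the integral over $X(q,0)$ of the sum of $i\,\Omega\wedge\overline{\Omega}$ over all the sheets of $Y$. Cover $X\subset\Mbar_{g,n+2}$ by finitely many charts and use a partition of unity. The branches are holomorphic on the Kummer covers. There, the preimages of $X(q,0)$ converge as analytic cycles to a cycle supported over $X$ as $q\rightarrow 0$. Since all branches restrict to $0$ on the limit, \eqref{energy} tends to $0$. But \eqref{energy} is a positive constant. \qed

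\subsection{Proof of Theorem \ref{ivanov}}
Putman and Wieland \cite[Theorem C]{PW} prove the following implication for $g\geq 3$. Suppose their conjecture holds in genus $g-1$ for all numbers of punctures and boundary components. Then
$$H_1(\Pi,\Q)=0$$
for every finite index subgroup $\Pi$ of the mapping class group of a genus $g$ surface with nonempty boundary and any number of punctures.

In the hypothesis, boundary components may be replaced by punctures. Capping them with punctured disks changes neither the fundamental group nor $S_K$, and induces a surjection of mapping class groups through which the action factors. By Theorem \ref{orbits}, the hypothesis holds for $g\geq 5$.

The group $\Mod_{g,n}$ is a quotient of the mapping class group of a surface with $n$ punctures and one boundary component. Hence, $H_1(\Pi,\Q)=0$ for every finite index subgroup $\Pi\subset\Mod_{g,n}$. Since $\Pi$ is finitely generated, the abelianization is finite. \qed

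\end{document}
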